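# A Beauville–Bogomolov theorem and abundance for foliations with numerically trivial canonical class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a foliation of any rank on a projective klt variety, with canonical singularities and $K_{\mathcal F}\equiv0$. We prove that $K_{\mathcal F}$ is torsion. We also prove that, after a quasi-étale cover, $\mathcal F$ is the product of a variety with trivial canonical class and a foliation whose tangent sheaf is a numerically flat vector bundle. This settles the Pereira–Touzet conjecture. For all projective manifolds, it also settles the Weinstein splitting and Hodge number conjectures of Druel, Pereira, Pym and Touzet. In particular, every Poisson structure on a Fano manifold has a zero.

## 1. Introduction

We work over $\mathbb C$. A foliation on a normal variety $X$ is a saturated subsheaf $\mathcal F\subset T_X$ closed under the Lie bracket, and $\mathcal O(-K_{\mathcal F})=\det\mathcal F$. It is *purely transcendental* if no algebraic curve tangent to it passes through a very general point.

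Canonical singularities are meant in McQuillan's sense, which includes that $K_{\mathcal F}$ is $\mathbb Q$-Cartier. Regular foliations on manifolds are canonical. When $K_{\mathcal F}\equiv0$, the foliation is canonical exactly when $X$ is not covered by rational curves tangent to it [D21, Lemma 5.9, Proposition 4.22].

A vector bundle is *numerically flat* if it and its dual are nef. Equivalently, it is nef with numerically trivial determinant.

### Results

**Theorem A.** *Let $X$ be a projective klt variety and $\mathcal F$ a foliation on $X$ with canonical singularities and $K_{\mathcal F}\equiv0$.*

1. *There are projective klt varieties $Y,Z$ with $K_Z\sim0$, and a quasi-étale cover $Y\times Z\to X$, on which $\mathcal F$ becomes $\mathcal H\boxplus T_Z$. Here $\mathcal H$ is a purely transcendental foliation on $Y$ that is locally free and numerically flat.*
2. *$K_{\mathcal F}\sim_{\mathbb Q}0$.*

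"Numerically flat" cannot be improved to "hermitian flat"; see Section 7.

**Corollary B** (Pereira–Touzet conjecture). *Let $\mathcal F$ be a foliation with canonical singularities on a projective manifold. Suppose that $\mathcal F$ is stable for some polarization and that its real Chern classes satisfy $c_1=0$, $c_2\neq0$. Then $\mathcal F$ is algebraically integrable.*

**Theorem C.** *Let $\mathcal F$ be a regular foliation with $K_{\mathcal F}\equiv 0$ on a projective manifold $X$. Then $\mathcal F$ has a holomorphic complement in $T_X$. For any such complement $\mathcal G$, the universal cover of $X$ is a product $(\mathbb C^m\times Z)\times M$ in which $\mathcal F$ and $\mathcal G$ become $T_{\mathbb C^m\times Z}$ and $T_M$. Here $Z$ is a simply connected projective manifold with $K_Z\sim0$.*

**Theorem D.** *Let $(X,\sigma)$ be a projective holomorphic Poisson manifold, and let $2k$ be the minimal dimension of a symplectic leaf.*

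1. *$h^{2j,0}(X)\ne0$ for $0\le j\le k$. In particular, if $h^{2,0}(X)=0$ then $\sigma$ has a zero.*
2. *The universal cover of $X$ is the Poisson product of a holomorphic symplectic manifold of dimension $2k$ and a Poisson manifold.*

These are Conjectures 1.6 and 1.4 of [DPPT24] in the projective case. They are stated there for compact Kähler manifolds. The non-projective case is not treated here.

### Previous results

- **Codimension one.** The structure theorem and abundance are due to Touzet [T] for regular foliations and to Loray–Pereira–Touzet [LPT] on projective manifolds. Druel [D21] and Druel–Ou [DO] treated singular varieties.
- **Higher codimension.** Theorem A was known for algebraically integrable foliations [D21] and for regular foliations of rank two [DPPT24]. Regular foliations of codimension two are studied in [D17]. Regular foliations *assumed* to be numerically flat are described in [PT] and [DPPT24]. Abundance and the splitting of $T_X$ were known on non-uniruled manifolds [LPT], and more generally for "cohomologically Kähler" foliations [DPPT24].
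- **The Pereira–Touzet conjecture** was posed for non-uniruled manifolds ([PT], [D17, Conjecture 6.7]). It was known in rank at most three [D17], and under stability hypotheses on symmetric powers of $\mathcal F$ ([HP], [CCP]).
- **Poisson structures.** Theorem D(2) was known when $\dim X\le5$, when $k\le1$, or when $\dim X-2k\le 1$. Theorem D(1) was known for $\dim X\le6$, for Fano sevenfolds, and for Fano eightfolds with $b_2=1$ [DPPT24]. Compact leaves with finite fundamental group are treated in [DPPT22].

### Method

We start from the key idea of [D21]: by global Reeb stability, the algebraic part of $\mathcal F$ splits off as a direct factor, leaving a purely transcendental foliation. Druel studies that factor by reduction modulo $p$, using arguments special to codimension one.

We use interpolation instead. On a leaf containing no algebraic curve, sections of $A^j$ separate jets of order much larger than $j$ (Section 2). Together with semistability, this forces numerical flatness (Section 3). Abundance follows by induction on the rank (Section 4).

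Counting Taylor expansions along leaves goes back to Bost [Bos] and Bogomolov–McQuillan [BM]. The use of Albanese maps and commutative groups in Section 4 follows the pattern of [LPT] and [D21, §11].

### Quoted results

**(Q1)** [D21, Proposition 8.14, Lemma 8.15]. For $X,\mathcal F$ as in Theorem A, there is a quasi-étale cover $Y\times Z\to X$, with $Y,Z$ projective klt and $K_Z\sim0$, on which $\mathcal F$ becomes $\mathcal H\boxplus T_Z$. The foliation $\mathcal H$ is purely transcendental and canonical, has $K_{\mathcal H}\equiv0$, and is semistable for every polarization.

**(Q2)** [DPS, Theorem 1.18, Corollary 1.19]. A numerically flat bundle on a projective manifold has a filtration by subbundles whose quotients come from irreducible unitary representations of $\pi_1$. Its real Chern classes vanish.

**(Q3)** [LT, Theorem 1.4], [D21b, Theorem 2.9]. Let $E$ be a reflexive sheaf on a projective klt $n$-fold, semistable for an ample $A$. Suppose its orbifold Chern characters satisfy $\widehat{\mathrm{ch}}_1(E)\cdot A^{n-1}=\widehat{\mathrm{ch}}_2(E)\cdot A^{n-2}=0$. Then the reflexive pull-back of $E$ to some quasi-étale cover is locally free and flat. Being flat and semistable, it is numerically flat.

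**(Q4)** [Cam, §2 and Theorem 7.8]. Call a projective manifold $W$ *special* if, for every $p>0$, no line bundle of Iitaka dimension $p$ maps nontrivially to $\Omega^p_W$. If $W$ is special, every complex linear representation of $\pi_1(W)$ has virtually abelian image.

**(Q5)** [Del, Corollaire 4.2.8]. Let $g$ be a smooth projective morphism onto a smooth variety. The determinant of any complex local subsystem of $R^ig_*\mathbb C$ has finite order.

## 2. Interpolation on a germ without algebraic curves

**Theorem 2.1.** *Let $X$ be a projective variety, $A$ an ample line bundle, and $x$ a smooth point. Let $L$ be a germ at $x$ of a complex submanifold that contains no branch at $x$ of an algebraic curve. Then for every integer $N\ge1$ there are arbitrarily large $j$ for which*

$$H^0(X,A^j)\longrightarrow A^j\otimes\mathcal O_{L,x}/\mathfrak m_x^{Nj+1}$$

*is surjective.*

*Proof.* Let $I$ be the ideal of $L$ in the analytic local ring at $x$, and put $\mathfrak a_M=I+\mathfrak m_x^M$ for $M\ge1$. This ideal is $\mathfrak m_x$-primary, so it defines an algebraic ideal sheaf cosupported at $x$. For an irreducible curve $C\subset X$, set

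$$o_M(C)=\sum_t\min\{\operatorname{ord}_tI,\;M\operatorname{ord}_t\mathfrak m_x\},$$

where $t$ runs over the points of the normalization of $C$ above $x$. Then

$$o_k(C)\ge \frac kM\,o_M(C)\qquad\text{for }k\le M.\tag{1}$$

**Claim.** *There is an $M$ such that $4N\,o_M(C)\le M\,(A\cdot C)$ for all curves $C$.*

Suppose not. For each $M$ choose a curve $C_M$ violating the inequality. It passes through $x$. By noetherianity there is a minimal Zariski closed set $Z\subset X$ that contains $C_M$ for infinitely many $M$. It is irreducible, contains $x$, and has dimension $e\ge1$.

The germ $Z\cap L$ has dimension at most $e-1$. Otherwise, cutting $Z$ by $e-1$ general very ample divisors through $x$ would give an algebraic curve with a branch in $L$.

By the Hilbert–Samuel theorem, $\mathcal O_Z/\mathfrak a_k\mathcal O_Z$ therefore has length $O(k^{e-1})$. On the other hand, $h^0(Z,A^j)$ grows like $j^e$. So for some large $j$ and $k=4Nj$ there is a nonzero section $s$ of $A^j\otimes\mathfrak a_k\mathcal O_Z$.

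If $C_M\subset Z$ and $M\ge k$, then (1) gives

$$o_k(C_M)>\frac{k}{4N}\,(A\cdot C_M)=j\,(A\cdot C_M).$$

Hence $s$ vanishes on $C_M$. The zero set of $s$ thus contains $C_M$ for infinitely many $M$, contradicting the minimality of $Z$. This proves the claim.

We now pass from curves to jets as one does for Seshadri constants. Let $\beta:X'\to X$ be the blow-up of $\mathfrak a_M$, and write $\mathfrak a_M\mathcal O_{X'}=\mathcal O(-E)$. The degree of $E$ on the strict transform of a curve $C$ is $o_M(C)$, and $-E$ is $\beta$-ample. So $M\beta^*A-4NE$ is nef. Since $\beta^*A-\varepsilon E$ is ample for small $\varepsilon>0$, the divisor $D=M\beta^*A-2NE$ is ample.

For $i\gg0$, Serre vanishing and [Laz, Lemma 5.4.24] give

$$H^1(X,A^{Mi}\otimes\mathfrak a_M^{2Ni})=H^1(X',\mathcal O(iD))=0.$$

With $j=Mi$, the space $H^0(X,A^j)$ thus surjects onto $A^j\otimes\mathcal O_X/\mathfrak a_M^{2Ni}$. The theorem follows, because $\mathfrak a_M^{2Ni}\subset I+\mathfrak m_x^{2Nj}$. ∎

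## 3. Numerical flatness

**Lemma 3.1.** *Let $S$ be a normal projective surface, $S^\circ$ the complement of a finite set, $A$ an ample line bundle, and $E$ a vector bundle of rank $r\ge1$ on $S$. Assume:*

1. *There is a smooth connected curve $C\in|A|$, contained in $S_{\rm reg}$, such that $E|_C$ is semistable of degree zero.*
2. *For every $N$ there are arbitrarily large $j$ for which some vector bundle $J$ on $S^\circ$ is generically generated by global sections and has a filtration with graded pieces $\operatorname{Sym}^lE\otimes A^j$, $0\le l\le Nj$.*

*Then $E$ is nef.*

*Proof.* Put $d=A^2$ and $r_l=\binom{l+r-1}{r-1}$, and let

$$Q(m)=\sum_{a=0}^m\big((m-a)d+1\big)=\tfrac12dm^2+O(m).$$

Suppose $E$ is not nef. We will find constants $\eta>0$ and $c'\in\mathbb N$ such that, for all $m\ge1$,

$$h^0(S,\operatorname{Sym}^lE\otimes A^m)\le\begin{cases}Q(m)\,r_l&\text{for all }l,\\ (1-\eta)\,Q(m)\,r_l&\text{for }l>c'm.\end{cases}\tag{2}$$

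We then show that (2) contradicts assumption 2.

*Step 1: a negative curve forces vanishing.* Let $S'\to S$ be a resolution that is an isomorphism over $S_{\rm reg}$. Let $P=\mathbb P(E_{S'})$ be the bundle of rank one quotients, with tautological line bundle $\zeta$.

There are a smooth projective curve $\Gamma$ and a map $g:\Gamma\to P$ with $\deg g^*\zeta\le-1$. As $\zeta$ is nef on the fibres of $P\to S$, the image of $\Gamma$ in $S$ is a curve. It meets the ample curve $C$ at some point $p$. Choose $\tilde p\in g(\Gamma)$ above $p$.

Fix an integer $c\ge1$ such that $g^*\Omega^1_P$ has a filtration whose quotients are line bundles of degree at most $c$.

View a nonzero $s\in H^0(\operatorname{Sym}^lE\otimes A^m)$ as a section of $\zeta^l\otimes A^m$ on $P$. Let $e$ be its multiplicity at a general point of $g(\Gamma)$. Its Taylor terms of order $e$ define a nonzero section of $g^*(\operatorname{Sym}^e\Omega^1_P\otimes\zeta^l\otimes A^m)$. Hence $ec-l+m\deg g^*A\ge0$, and

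$$\operatorname{mult}_{\tilde p}s\ \ge\ e\ \ge\ (l-m\deg g^*A)/c.\tag{3}$$

*Step 2: counting along the flag $p\in C$.* This is a count of leading terms in the style of Okounkov. Choose local coordinates $(x,y)$ at $p$ with $C=\{y=0\}$, and trivialize $E$ and $A$ near $p$. Write

$$s=\sum y^ax^b\,s_{ab},\qquad s_{ab}\in\operatorname{Sym}^lE_p.$$

Let $(a,b)$ be the lexicographically first pair with $s_{ab}\ne0$.

Then $s$ induces a nonzero section of $(\operatorname{Sym}^lE\otimes A^{m-a})|_C$ vanishing to order $b$ at $p$. This bundle is semistable of slope $(m-a)d$, so $0\le b\le(m-a)d$. There are $Q(m)$ such pairs, and all satisfy $a+b\le md$.

Filter the space of sections by the leading pair. Each graded piece embeds in $\operatorname{Sym}^lE_p$ by $s\mapsto s_{ab}$. This gives the first bound in (2).

Now put $\delta=1/(2c)$ and $c'=2(\deg g^*A+cd)$, and let $l>c'm$. Regard $s_{ab}$ as a form of degree $l$ on $\mathbb P(E_p)$. By (3),

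$$\operatorname{mult}_{\tilde p}s_{ab}\ge\operatorname{mult}_{\tilde p}s-(a+b)>\delta l.$$

The forms with this property make up a subspace of codimension

$$\binom{\lfloor\delta l\rfloor+r-1}{r-1}\ge(\delta/2)^{r-1}r_l.$$

Here we used $\lfloor\delta l\rfloor+i\ge\delta(l+i)/2$ for $i\ge1$. This gives the second bound in (2), with $\eta=(\delta/2)^{r-1}$.

*Step 3: the contradiction.* Fix positive integers $K,N$. Take $j$ and $J$ as in assumption 2, and put $m=(K+1)j$.

The bundle $J$ has rank $R=\binom{Nj+r}{r}$ and contains $\mathcal O^{\oplus R}$. By normality, sections of $\operatorname{Sym}^lE\otimes A^m$ over $S^\circ$ extend to $S$. Hence

$$R\,h^0(S,A^{Kj})\le h^0(S^\circ,J\otimes A^{Kj})\le\sum_{l\le Nj}h^0(S,\operatorname{Sym}^lE\otimes A^m)\le Q(m)\left((1-\eta)R+\binom{c'm+r}{r}\right).$$

Divide by $R\,Q(m)$ and let $j\to\infty$:

$$\Big(\frac K{K+1}\Big)^2\le1-\eta+\Big(\frac{c'(K+1)}N\Big)^r.$$

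Letting $N\to\infty$ and then $K\to\infty$ gives $\eta\le0$, a contradiction. ∎

**Theorem 3.2.** *Let $Y$ and $\mathcal H$ be as in (Q1). Then $\mathcal H$ becomes locally free and numerically flat on a quasi-étale cover of $Y$.*

*Proof.* We may assume that $\mathcal H\neq0$. Then $n=\dim Y\ge2$, since $\mathcal H$ is purely transcendental.

Put $E=\mathcal H^*$. Let $Y^\circ\subset Y_{\rm reg}$ be the open set where $\mathcal H$ is a subbundle of the tangent bundle. Its complement has codimension at least two. By the restriction theorem [Fle], there is a very ample $A$ such that $E$ is semistable of degree zero on a general complete intersection curve of members of $|A|$.

Let $J^i(A^j)$ be the bundle on $Y^\circ$ of $i$-jets of sections of $A^j$ along the leaves. It is the algebraic vector bundle dual to the sheaf of differential operators $A^j\to\mathcal O$ of order at most $i$ along $\mathcal H$. Its fibre at $x$ is $A^j\otimes\mathcal O_{L_x,x}/\mathfrak m_x^{i+1}$, where $L_x$ is the germ of the leaf through $x$. The order of vanishing filters it, with graded pieces $\operatorname{Sym}^lE\otimes A^j$ for $0\le l\le i$. Taking jets gives a map $H^0(Y,A^j)\otimes\mathcal O\to J^i(A^j)$.

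Let $S$ be a very general complete intersection surface of members of $|A|$, with $S=Y$ if $n=2$. Then $S$ is klt, $E|_S$ is reflexive, and $S\setminus Y^\circ$ is finite. Moreover $S$ contains a point $x\in Y^\circ$ lying on no algebraic curve tangent to $\mathcal H$. By Theorem 2.1, for every $N$ there are arbitrarily large $j$ such that $J^{Nj}(A^j)$ is generated at $x$ by global sections.

Since $S$ has quotient singularities, there is a finite cover $\gamma:\widehat S\to S$, with $\widehat S$ normal, such that $\widehat E=(\gamma^*E|_S)^{**}$ is locally free. By the definition of orbifold Chern classes [LT, §2],

$$\widehat{\mathrm{ch}}_2(E)\cdot A^{n-2}=\mathrm{ch}_2(\widehat E)/\deg\gamma.$$

We apply Lemma 3.1 to $(\widehat S,\gamma^*A,\widehat E)$. The preimage of a general member of $|A|$ is a smooth connected curve in $\widehat S_{\rm reg}$. Semistability is preserved by finite covers of curves, so assumption 1 holds. The pull-backs of the jet bundles give assumption 2.

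So $\widehat E$ is nef. Its determinant is the pull-back of $K_{\mathcal H}\equiv0$, so $\widehat E$ is numerically flat. By (Q2) on a resolution, $\mathrm{ch}_2(\widehat E)=0$. Now (Q3) applies to $E$. ∎

## 4. Abundance

Call a locally free subsheaf $V\subset T_X$ on a projective variety a *flat system* if it is closed under the Lie bracket and is numerically flat as a vector bundle. We do not require $V$ to be saturated. We call $V$ purely transcendental if its saturation is.

**Theorem 4.1.** *If $V$ is a purely transcendental flat system on a normal projective variety $X$, then $\det V$ is torsion.*

Let $\tau:X'\to X$ be projective, surjective and generically finite. If local sections of $V$ lift to vector fields on $X'$, then $\tau^*V$ is again a purely transcendental flat system. It suffices to prove the theorem for $\tau^*V$. Vector fields lift in the following cases.

- **(a)** $\tau$ is the normalization [Sei], or the functorial resolution of a normal variety [GKK, Corollary 4.7].
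- **(b)** $X'\subset X\times B$ is the closure of the graph of a rational map $X\dashrightarrow B$ whose differential kills $V$. Indeed, $(v,0)$ is tangent to $X'$ for every local section $v$ of $V$.
- **(c)** $\tau$ is a finite cover of normal varieties whose branch divisors are $V$-invariant. This can be checked in codimension one, where $t=s^e$ and $t\partial_t=\frac1e s\partial_s$.

A *first integral* of $V$ is a rational function killed by $V$.

**Lemma 4.2.** *Let $V$ be a flat system without nonconstant first integrals on a projective manifold $W$. Then there is a connected finite étale cover $W'\to W$ such that either $q(W')>0$, or $q(W')=0$ and $V$ is trivial on $W'$.*

*Proof.* We first show that $W$ is special, using Bogomolov's classical argument with unitary coefficients.

Suppose $\theta:\mathcal L\to\Omega_W^p$ is nonzero and $\kappa(\mathcal L)=p>0$. Choose $s_0,\dots,s_p\in H^0(\mathcal L^m)$ such that the functions $u_i=s_i/s_0$, $1\le i\le p$, are algebraically independent. On a smooth projective generically finite cover of $W$, write $s_i=t_i^m$, where the $t_i$ are sections of the pull-back of $\mathcal L$.

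Let $U$ be a unitary flat bundle and $\xi:\mathcal L\to\Omega_W^q\otimes U$ any morphism. On the cover, the forms $\xi(t_i)=(t_i/t_0)\,\xi(t_0)$ are holomorphic with unitary flat coefficients. They are closed by the Kähler identities. It follows that $du_i\wedge\xi=0$ for all $i$.

Consequently $\xi=0$ if $q<p$. Also, $\theta$ is generically a multiple of $du_1\wedge\dots\wedge du_p$.

Since $V$ does not kill $u_1$, contracting $\theta$ with $V$ gives a nonzero map $\mathcal L\to\Omega_W^{p-1}\otimes V^*$. By (Q2), it induces a nonzero map $\mathcal L\to\Omega_W^{p-1}\otimes U$ for some unitary flat $U$. This is a contradiction, so $W$ is special.

Now assume that every finite étale cover of $W$ has $q=0$. Then no finite index subgroup of $\pi_1(W)$ surjects onto $\mathbb Z$. By (Q4), the unitary representations attached to $V$ by (Q2) have finite image. On a finite étale cover, $V$ is then an iterated extension of trivial bundles. It is trivial there because $H^1(\mathcal O)=0$. ∎

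*Proof of Theorem 4.1.* We use induction on the rank $r$, the case $r=0$ being trivial. By (a) we may assume that $X$ is smooth.

**Step 1: the fibration by first integrals.** Let $K\subset\mathbb C(X)$ be the field of first integrals. It is algebraically closed in $\mathbb C(X)$. Let $B$ be a normal projective model of $K$, possibly a point. By (a) and (b) we may assume that $f:X\to B$ is a morphism.

Every prime divisor $D$ that does not dominate $B$ is $V$-invariant. Indeed, $D$ is a component of the pull-back of an effective Cartier divisor on $B$. Near a general point of $D=\{t=0\}$, the sheaf $V$ therefore kills a function $ut^e$ with $u$ a unit and $e>0$. So $t$ divides $v(t)$ for every $v\in V$.

Let $W$ be the geometric generic fibre of $f$. It is a smooth connected projective variety over $\overline K$. Since $\overline K(W)=\mathbb C(X)\otimes_K\overline K$, the flat system $V_W$ has no nonconstant first integral. The same holds on finite covers of $W$, because the coefficients of the minimal polynomial of a first integral are first integrals.

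The statement of Lemma 4.2 is algebraic, and $\overline K\cong\mathbb C$ as abstract fields. So the lemma gives a cover $W'\to W$. This cover is defined over a finite extension $K'$ of $K$, and it spreads out to a finite étale cover of the preimage in $X$ of a dense open subset of $B$. The normalization of $X$ in this cover is therefore branched only along invariant divisors.

By (c) and (a), we may replace $X$ by a resolution of that normalization, and $B$ by its normalization in $K'$. This replaces $W$ by $W'$. In the same way we may make any further finite extension of $K$. We are left with two cases.

**Step 2: the case where $q(W)=0$ and $V_W$ is trivial.** Since $q(W)=0$, the group $\operatorname{Aut}^0(W)$ is linear. The space $\mathfrak g=H^0(W,V_W)$ is an $r$-dimensional subalgebra of its Lie algebra.

No positive-dimensional algebraic subgroup has Lie algebra contained in $\mathfrak g$. Otherwise its orbits would give positive-dimensional subvarieties tangent to $V$ through a general point of $X$.

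Let $G$ be the smallest algebraic subgroup with $\mathfrak g\subset\operatorname{Lie}G$. By Chevalley's theorem, $\operatorname{Lie}[G,G]=[\mathfrak g,\mathfrak g]\subset\mathfrak g$ [Bor, §7]. So $G$ is commutative, and $G=T\times\mathbb G_a^s$ with $T$ a torus. Every linear subspace of $\operatorname{Lie}\mathbb G_a^s$ is algebraic, so $\mathfrak g\cap\operatorname{Lie}\mathbb G_a^s=0$. Hence the differentials of the characters of $G$ span $\mathfrak g^*$.

Take a $G$-linearized very ample line bundle on $W$. Each $T$-weight space of its sections contains a nonzero vector fixed by $\mathbb G_a^s$, which is then an eigenvector of $G$. The differences of the weights generate the character group of $T$, because $T$ acts faithfully.

Taking ratios of these eigenvectors, we find rational functions $\varphi_1,\dots,\varphi_r$ on $W$ such that the forms $d\log\varphi_i$ restrict on $V_W$ to a basis of $\mathfrak g^*$. After a finite extension of $K$, they are rational functions on $X$.

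The form $d\log\varphi_1\wedge\dots\wedge d\log\varphi_r$ restricts to a nonzero rational section of $\det V^*$. This section has no pole on the generic fibre. It has no pole along the remaining prime divisors either, since they are $V$-invariant. So $\det V^*$ is effective and numerically trivial, hence trivial.

**Step 3: the case $q(W)>0$.** Let $B^\circ$ be a smooth dense open subset of $B$ over which $f$ is smooth, and put $X^\circ=f^{-1}(B^\circ)$. Fix a Kähler form $\omega$ on $X$ in an integral class.

On $X^\circ$, consider the polarized variation of Hodge structure $\mathbb V=f^*R^1f_*\mathbb C$. Its Hodge bundle is $\mathcal E=f^*f_*\Omega^1_{X^\circ/B^\circ}$. Up to a constant factor, the Hodge norm is the $L^2$ norm of one-forms on the fibres.

Since $V$ is tangent to the fibres, evaluation of forms gives a morphism

$$\psi:\mathcal E\longrightarrow V^*|_{X^\circ}.$$

It is nonzero, since otherwise the Albanese map of $W$ would provide nonconstant first integrals.

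*The map $\psi$ is bounded* for the Hodge metric on $\mathcal E$ and any smooth metric on $V$ over $X$. To see this, cover $X$ by finitely many relatively compact subsets of coordinate charts on which $V$ has a frame. Fix a radius $\rho>0$ such that coordinate balls of radius $2\rho$ centred in these subsets stay in the charts.

Let $x\in X^\circ$ and $b=f(x)$. Let $\alpha\in H^0(X_b,\Omega^1)$, and let $v$ be a member of the frame near $x$. The function $\alpha(v)$ is holomorphic on $X_b\cap\mathbb B(x,\rho)$. This is a closed complex submanifold of the ball, hence a minimal submanifold. The mean value inequality for subharmonic functions on minimal submanifolds [CM, Chapter 1] gives

$$|\alpha(v)(x)|^2\le C\int_{X_b\cap \mathbb B(x,\rho)}|\alpha(v)|^2\,d\mathrm{vol}\le C'\|\alpha\|_{L^2}^2,$$

with constants independent of $x$ and $\alpha$. This proves boundedness.

*A flat piece of the Hodge bundle.* Take a filtration $0=V_0\subset V_1\subset\dots\subset V$ as in (Q2). Let $i$ be the first index such that the transpose $\psi^t$ is nonzero on $V_i$. Put $U=V_i/V_{i-1}$, with its flat metric. Then $\psi^t$ induces a nonzero bounded holomorphic map $u:U\to\mathcal E^*$ on $X^\circ$.

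On $\mathcal E$, the Gauss–Manin connection is $\nabla+\vartheta$, where $\nabla$ is the Chern connection and $\vartheta$ is the Higgs field. Griffiths' curvature formula [Gri] reads

$$\langle\Theta_{\mathcal E}(\xi,\bar\xi)e,e\rangle=|\vartheta(\xi)e|^2.\tag{4}$$

So $U^*\otimes\mathcal E^*$ has seminegative curvature, and $\partial\bar\partial|u|^2(\xi,\bar\xi)\ge|\nabla_\xi u|^2$. The bounded plurisubharmonic function $|u|^2$ extends to the compact manifold $X$, so it is constant. Hence $u$ is parallel.

Since $\pi_1(X^\circ)\to\pi_1(X)$ is surjective, $U|_{X^\circ}$ is irreducible, and so $u$ is injective. Let $\mathcal E'$ be the orthogonal complement of the kernel of the parallel surjection $u^t:\mathcal E\to U^*$. Then $\mathcal E'$ is a parallel subbundle, and $u^t|_{\mathcal E'}$ has a parallel inverse $w:U^*\to\mathcal E'$.

The curvature of $\mathcal E$ vanishes on $\mathcal E'$, because $U^*$ is flat. By (4), so does $\vartheta$. Thus $U^*|_{X^\circ}$ is a local subsystem of $\mathbb V$. By (Q5), $\det U$ has finite monodromy, so it is torsion on $X$.

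*The induction.* The holomorphic map $\psi\circ w:U^*\to V^*$ is bounded, so it extends to $X$. Its transpose $V\to U$ restricts on $V_i$ to the quotient map. It is therefore surjective. Let $V'$ be its kernel.

The bundle $V'^*$ is a quotient of $V^*$ and has numerically trivial determinant. So $V'$ is numerically flat.

On each fibre $X_b$ with $b\in B^\circ$, the parallel subbundle $\mathcal E'$ is a fixed subspace of $H^0(X_b,\Omega^1)$. There $V'$ is the common kernel in $V$ of these closed forms. Hence $V'$ is closed under the Lie bracket.

So $V'$ is a purely transcendental flat system of smaller rank. By induction $\det V'$ is torsion, and so is $\det V=\det V'\otimes\det U$. ∎

## 5. Proofs of Theorem A, Corollary B and Theorem C

*Proof of Theorem A.* Part 1 follows from (Q1) and Theorem 3.2. Then $\mathcal H$ is a purely transcendental flat system, so $K_{\mathcal H}$ is torsion by Theorem 4.1. The pull-back of $K_{\mathcal F}$ to $Y\times Z$ is $\mathrm{pr}_Y^*K_{\mathcal H}+\mathrm{pr}_Z^*K_Z$, which is torsion. Pushing forward to $X$ gives part 2. ∎

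*Proof of Corollary B.* The cover in Theorem A is étale, by purity of the branch locus. Let $\mathcal F^a\subset\mathcal F$ be the largest algebraically integrable subfoliation [LPT, §2.3]. Its pull-back to $Y\times Z$ is $\mathrm{pr}_Z^*T_Z$, so $c_1(\mathcal F^a)=0$.

By stability, $\mathcal F^a=\mathcal F$ or $\mathcal F^a=0$. In the second case $Z$ is a point, so $\mathcal F$ is numerically flat. This contradicts $c_2(\mathcal F)\ne0$. ∎

*Proof of Theorem C.* We use two further results on compact Kähler manifolds.

- A regular foliation with numerically flat tangent bundle is hermitian flat and has a holomorphic complement [DPPT24, Theorem 1.1].
- If $T_Y=\mathcal H\oplus\mathcal G_Y$ with $\mathcal H$ involutive and hermitian flat of rank $m$, then the universal cover of $Y$ is $\mathbb C^m\times M$, compatibly with the splitting [PT, Theorem 2].

Apply Theorem A. The cover is étale, so both factors are smooth. By the Beauville–Bogomolov theorem [Bea], a finite étale cover of the second factor is the product of an abelian variety and a simply connected manifold. Move the abelian variety into the first factor.

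We obtain a finite étale cover $Y\times Z\to X$ on which $\mathcal F$ becomes $\mathcal H\boxplus T_Z$. Now $\mathcal H$ is regular and numerically flat, while $Z$ is simply connected with $K_Z\sim0$. In particular $H^0(Z,T_Z)=0$.

By the first result, the sequence $0\to\mathcal F\to T_X\to T_X/\mathcal F\to0$ splits on this cover. Pull-back by a finite étale cover is injective on coherent cohomology, so the sequence splits on $X$.

Let $\mathcal G$ be any complement. On $Y\times Z$, consider the projector onto $\mathcal F$ with kernel $\mathcal G$. It is the identity on $\mathrm{pr}_Z^*T_Z$. Moreover

$$\operatorname{Hom}(\mathrm{pr}_Y^*T_Y,\mathrm{pr}_Z^*T_Z)=0,\qquad\operatorname{End}(\mathrm{pr}_Y^*T_Y)=\operatorname{End}(T_Y).$$

So $\mathcal G$ pulls back to $\mathrm{pr}_Y^*\mathcal G_Y$, where $T_Y=\mathcal H\oplus\mathcal G_Y$. The second result finishes the proof. ∎

## 6. Poisson manifolds

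The new input in the proof of Theorem D is Theorem C, which is used twice. The Hodge-theoretic step is taken from [LPT] and [DPPT24, §3]. The splitting of $\sigma$ follows Frejlich–Mărcuţ, as presented in [DPPT22, §2].

*Proof of Theorem D.* We may assume $k>0$.

**Part 1.** The locus where $\sigma$ has rank $2k$ is Zariski closed, nonempty, and invariant under local Hamiltonian flows. Let $S$ be a minimal subset of it with these three properties. The irreducible components and the singular locus of $S$ are also invariant. So $S$ is a connected Poisson submanifold. Put $s=\dim S$.

The symplectic foliation $\mathcal F_S$ is regular of rank $2k$, and $v=\sigma^k|_S$ trivializes its determinant. By Theorem C, $\mathcal F_S$ is a direct summand of $T_S$. So there is a holomorphic $2k$-form $\alpha_0$ on $S$ with $\alpha_0(v)=1$.

Let $\omega$ be a Kähler form on $X$. The $(0,2k)$-form $\iota_{\sigma^k}\omega^{2k}$ is $\bar\partial$-closed. It is therefore Dolbeault cohomologous to $\bar\mu$ for some $\mu\in H^0(X,\Omega_X^{2k})$.

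For any holomorphic $2k$-form $\alpha$ on $S$, the function $\alpha(v)$ is constant. Stokes' theorem and a pointwise computation give

$$\int_S\alpha\wedge\bar\mu\wedge\omega^{s-2k}=\int_S\alpha\wedge\iota_v\omega^{2k}\wedge\omega^{s-2k}=c\,\alpha(v)\int_S\omega^s,$$

where $c\neq0$ depends only on $k$ and $s$.

Taking $\alpha=\alpha_0$ shows that $\mu|_S\ne0$. Taking $\alpha=\mu|_S$ then shows that $\mu(v)\ne0$. So $\mu(\sigma^k)$ is a nonzero constant on $X$. The holomorphic $2j$-forms $\iota_{\sigma^{k-j}}\mu$ are therefore nonzero for $0\le j\le k$.

**Part 2.** Put $\tau=\iota_{\sigma^{k-1}}\mu$ and $\theta=\sigma^\sharp\tau^\flat\in\operatorname{End}(T_X)$.

At a point of $S$, the form $\tau$ restricts on $\mathcal F_S$ to a nonzero multiple of the symplectic form. There $\theta$ has image $\mathcal F_S$ and acts on it by a scalar $\lambda\ne0$. The characteristic polynomial of $\theta$ is constant on $X$, so it equals $t^{\dim X-2k}(t-\lambda)^{2k}$.

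Let $T_X=\mathcal F\oplus\mathcal G$ be the decomposition into generalized eigenbundles for $\lambda$ and $0$. Since $\theta\sigma^\sharp=\sigma^\sharp\theta^t$, we have $\sigma=\sigma_{\mathcal F}+\sigma_{\mathcal G}$ with $\sigma_{\mathcal F}\in\wedge^2\mathcal F$ and $\sigma_{\mathcal G}\in\wedge^2\mathcal G$. The first term is nondegenerate, because $\theta$ is invertible on $\mathcal F$.

The inverse of $\sigma_{\mathcal F}$ is a holomorphic two-form $\eta$ on $X$ with kernel $\mathcal G$. It is closed because $X$ is projective. So $\mathcal G$ is involutive, and $\eta$ is locally pulled back from the leaf space of $\mathcal G$.

It follows that local functions constant along $\mathcal G$ are closed under the Poisson bracket. Their Hamiltonian fields span $\mathcal F$, so $\mathcal F$ is involutive too. Its determinant is trivialized by $\sigma_{\mathcal F}^k$.

By Theorem C, the universal cover of $X$ is $N\times M$, with $\mathcal F=T_N$ and $\mathcal G=T_M$. The form $\eta$ comes from a symplectic form on $N$. The Hamiltonian fields of local functions on $N$ span $T_N$ and preserve both $\sigma$ and $\sigma_{\mathcal F}$. So they preserve $\sigma_{\mathcal G}$, which therefore comes from $M$. Thus $N\times M$ is a Poisson product. ∎

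## 7. Sharpness

The following foliation satisfies the hypotheses of Theorem A and is purely transcendental, but is not hermitian flat on any finite étale cover.

Let $T=E\times E$, with $E$ an elliptic curve and linear coordinates $u_1,u_2$. Each symmetric integer matrix $(m_{ab})$ gives a line bundle on $T$ whose first Chern class is a fixed multiple of $\sum m_{ab}\,du_a\wedge d\bar u_b$. Let $L_1$ and $L_2$ correspond to the identity matrix and to $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. The constant vector field $v=(1,\sqrt2-1)$ satisfies

$$\iota_vc_1(L_2)=\sqrt2\;\iota_vc_1(L_1)\ne0\quad\text{in }H^1(T,\mathcal O_T).$$

Consider the Atiyah sequence $0\to\mathcal O_T^2\to\mathrm{At}\to T_T\to0$ of the $\mathbb G_m^2$-bundle defined by $(L_1,L_2)$. By the displayed relation, $\mathrm{At}$ contains a nonsplit extension

$$0\to\mathcal O_T\cdot(1,\sqrt2)\to V\to\mathcal O_T\cdot v\to0.$$

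It is closed under brackets because $(1,\sqrt2)$ is central.

Let $X=\mathbb P(\mathcal O\oplus L_1)\times_T\mathbb P(\mathcal O\oplus L_2)$. The pull-back of $V$ is a subbundle of $T_X$ away from the four torus-fixed sections, which have codimension two. It is therefore a foliation $\mathcal F$ with $K_{\mathcal F}\sim0$.

No algebraic curve in $T$ is tangent to $v$, since $\sqrt2-1\notin\operatorname{End}(E)\otimes\mathbb Q$. No algebraic curve in $\mathbb G_m^2$ is tangent to $z_1\partial_{z_1}+\sqrt2\,z_2\partial_{z_2}$. So $\mathcal F$ is purely transcendental, and hence canonical.

The extension remains nonsplit on $X$ and on its finite étale covers. So $\mathcal F$ is not polystable there, and cannot be hermitian flat.
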